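\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pl}{\preccurlyeq}

\begin{document}

\title{Lipschitz homotopies of mappings to simply connected spaces}
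\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Homotopic $L$-Lipschitz mappings from a sphere to $S^2$ are joined by an $O(L)$-Lipschitz homotopy. We find all simply connected finite complexes that share this property with $S^2$; they need not be formal. For every simply connected finite target we show that the optimal Lipschitz constant of a null-homotopy is a rational power of $L$ up to logarithms, and that the Lipschitz constant in the space variable can be kept linear.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Setting}

Throughout, $X$ is a connected finite complex, $Y$ is a simply connected finite complex, both have piecewise Euclidean metrics, and $L\ge2$. Berdnikov~\cite{Berd} proved that homotopic $L$-Lipschitz mappings $S^3\to S^2$ are $O(L)$-Lipschitz homotopic. We determine all targets for which such a bound holds. Let $Y_0$ be a formal simply connected finite complex with the same rational cohomology ring as $Y$, and consider two conditions.
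\begin{itemize}
\item[(E)] The graded ring $H^*(Y;\R)$ embeds in a finite product of exterior algebras $\Lambda^*\R^{n_i}$.
\item[(P)] The groups $\pi_n(Y)$ and $\pi_n(Y_0)$ have the same rank for every $n$.
\end{itemize}

\begin{theorem}\label{linear}
The following are equivalent.
\begin{enumerate}
\item For every $n$, homotopic $L$-Lipschitz mappings $S^n\to Y$ are joined by $O(L)$-Lipschitz homotopies.
\item For every $X$, null-homotopic $L$-Lipschitz mappings $X\to Y$ have $O(L)$-Lipschitz null-homotopies.
\item $Y$ satisfies {\rm(E)} and {\rm(P)}.
\end{enumerate}
\end{theorem}

For the remaining targets we find the order of growth. Let $N_{X,Y}(L)$ be the infimum of those $L'\ge L$ for which every null-homotopic $L$-Lipschitz mapping $X\to Y$ has an $L'$-Lipschitz null-homotopy $X\times[0,1]\to Y$. Put $\ell(L)=1$ if (E) holds and $\ell(L)=1+\log L$ otherwise.

\begin{theorem}\label{exponent}
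For all $X$ and $Y$ there are a rational number $\alpha=\alpha(X,Y)$ and a constant $C$ such that
\[C^{-1}L^\alpha\,\ell(L)^{-C}\le N_{X,Y}(L)\le CL^\alpha\,\ell(L)^C.\]
For $X=S^n$ the exponent is given by \eqref{alpha}. We have $\alpha(X,Y)=1$ for all $X$ exactly when {\rm(P)} holds. If {\rm(E)} fails, then $N_{S^n,Y}(L)\ge cL(\log L)^c$ for some $n$ and some $c>0$.
\end{theorem}

As in~\cite{Berd}, a homotopy is $A_t\times B_x$-Lip if its Lipschitz constant is at most $A$ in time and at most $B$ in space. The spatial half of the linear bound needs no further hypothesis.

\begin{theorem}\label{thick}
For all $X$ and $Y$ there is $p$ such that every null-homotopic $L$-Lipschitz mapping $X\to Y$ has an $O(L^p_t\times L_x)$-Lip null-homotopy.
\end{theorem}

The closest earlier results, due to Berdnikov--Manin and Berdnikov--Guth--Manin, concern formal targets. They are an input to our proof.

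\begin{theorem}[{\cite[Theorem A]{BM}, \cite[Theorems B and C]{BGM}}]\label{known}
If $Y$ is formal, then $N_{X,Y}(L)\le CL\,\ell(L)^C$. Moreover, $N_{X,Y}(L)=O(L)$ for all $X$ if and only if {\rm(E)} holds.
\end{theorem}

Less was known without formality.
\begin{itemize}
\item Manin~\cite{Man} proved $N_{X,Y}(L)=O(L^2)$, and superlinear lower bounds for particular targets go back to~\cite{CDMW}. Whether linear null-homotopies force formality was left open in~\cite{BM}. We will see that they do not.
\item A linear spatial bound was suggested by Gromov~\cite{Gro}; see \cite[Conjecture 1]{CMW}. For null-homotopies it was proved in~\cite{Man} when $Y$ has positive weights, and both \cite{Man} and \cite{BMW} ask whether that hypothesis is needed. For homotopies between arbitrary homotopic mappings the bound is false~\cite{BMW}.
\end{itemize}

\subsection{Formalization of the techniques}

Let $(\g,\partial)$ be the minimal Quillen model of $Y$ \cite[\S24]{FHT}, tensored with $\R$. Thus $\g$ is the free graded Lie algebra on $W$, where $W_q=\tilde H_{q+1}(Y;\R)$, and $H_{n-1}(\g,\partial)=\pi_n(Y)\otimes\R$. Write $\g^k_q$ for the part of degree $q$ and bracket length $k$, so that $1\le k\le q$, and put $F^k=\bigoplus_{j\ge k}\g^j$. We have $\partial=\partial_0+\partial_1+\cdots$, where $\partial_j$ raises length by $j+1$. The term $\partial_0$ is dual to the cup product, and $(\g,\partial_0)$ is the model of $Y_0$.

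For a nonzero boundary $z$ let $a(z)=\max\{k:z\in F^k\}$ and $b(z)=\max\{k:z\in\partial F^k\}$. Always $a(z)\ge b(z)+1$. The exponent for spheres is
\begin{equation}\label{alpha}
\alpha(S^n,Y)=\max_{0\ne z\in\partial\g_n}\frac{n-1+a(z)}{n+b(z)},
\end{equation}
understood as $1$ if $\partial\g_n=0$. Here are two examples.
\begin{itemize}
\item For $Y=(S^2_a\vee S^2_b)\cup_{[a,[a,b]]}D^5$ the function $N_{S^4,Y}$ has the exact order $L^{6/5}$.
\item The complex $Y=(S^3_a\vee S^3_b\vee S^3_c\vee S^3_d\vee S^5_e)\cup_{[a,e]+[b,[c,d]]}D^8$ has a nonzero triple Massey product, so it is not formal. Here $Y_0=(S^3\times S^5)\vee S^3\vee S^3\vee S^3$, and (E) holds. The homology of $(\g,\partial_0)$ lies in even degrees, so the spectral sequence of the filtration $F^k$ degenerates and (P) holds. Hence $Y$ has linear null-homotopies.
\end{itemize}

\begin{remark*}
A non-formal complex is asserted in~\cite{BM} to lack linear null-homotopies. From memory, and without having been able to check that passage, we believe it is our second example, with the mappings $g_j=[[j^3a,j^5e],[j^3b,[j^3c,j^3d]]]$ as witnesses. If so, the assertion conflicts with Theorem~\ref{linear}. These $g_j$ can be contracted using Theorem~\ref{known} alone. The manifold $(S^3\times S^5)\#(S^3\times S^5)$ is formal, satisfies (E), and maps to $Y$ with its four spheres going to $a,e,b,[c,d]$. So $[j^3a,j^5e]$ is $O(j)$-Lipschitz homotopic to $-[j^3b,j^5[c,d]]$. This moves $g_j$ into $S^3_b\vee S^3_c\vee S^3_d$, where it is a multiple of the Whitehead square of a class in $\pi_7$. That square vanishes, and the wedge has linear null-homotopies.
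\end{remark*}

We replace mappings by $\g$-valued forms, a version of Chen's formal connections~\cite{Chen}. Let $\Omega^*(K)$ be the algebra of Whitney flat forms on a complex $K$. These are bounded forms with bounded differential; they can be restricted to subcomplexes, glued along them, and pulled back by Lipschitz mappings \cite{Whi}, \cite[\S2]{BM}. For $\tau\in[0,1]$ put
\[\A^p(K)=\bigoplus_q\Omega^{q+p}(K)\otimes\g_q,\qquad D_\tau=d+\sum_j\tau^j\partial_j,\qquad D=D_1.\]

\begin{definition}
A \textbf{$\tau$-field} is an $\omega\in\A^1(K)$ with $D_\tau\omega+\frac12[\omega,\omega]=0$. A \textbf{field} is a $1$-field. A \textbf{gauge} is an element $\xi\in\A^0(K)$. It acts on $\tau$-fields by
\begin{equation}\label{gauge}
\omega^\xi=e^{-\ad\xi}\omega+\frac{1-e^{-\ad\xi}}{\ad\xi}\,D_\tau\xi.
\end{equation}
We write $\ph_\tau(\eta)$ for the $\tau$-field $0^\eta$, put $\ph=\ph_1$, and call $\eta$ a \textbf{potential} of $\ph_\tau(\eta)$. A field that has a potential is \textbf{trivial}.
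\end{definition}

The series are finite, and $(\omega^\xi)^\zeta=\omega^{\xi*\zeta}$, where $*$ is the Campbell--Hausdorff product. Fix a bihomogeneous basis of $\g$. Let $|\beta|$ be the largest comass of a coefficient of $\beta$, and let $\beta^k$ be the part of length $k$. The \textbf{norm on scale $r\ge1$} is
\[\|\beta\|_r=\max_k r^{p-k}|\beta^k|,\qquad\beta\in\A^p(K).\]
A field is the same as a DGA homomorphism $C^*(\g,\partial)\to\Omega^*(K)$. So the quasi-isomorphism that makes $\g$ a model of $Y$ is a field $\theta$ on $Y$.

\medskip
\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{Mappings}&\textbf{Fields}\\ \hline
$f:K\to Y$&$\omega=f^*\theta$\\ \hline
homotopy rel $A$&gauge vanishing on $A$\\ \hline
null-homotopy&potential\\ \hline
Lipschitz constant $O(1)$&$\|\omega\|_1=O(1)$\\ \hline
\end{tabular}
\end{center}

\subsection*{This paper and beyond}

On a domain of size $R$, taking primitives produces fields that are bounded on scale $R$. Manin's shadowing principle, which turns fields back into mappings, needs a bound on scale $1$. We close this gap for every $Y$. Earlier proofs used scaling self-maps, which a general $Y$ does not have. We use instead that $D-D_0$ has norm $O(1/R)$ on scale $R$, so that $Y$ resembles $Y_0$ on large scales.

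Regarding $Y$ as a deformation of $Y_0$ is an idea of Halperin and Stasheff~\cite{HS}. Its metric use here is modelled on the comparison of a nilpotent group with its asymptotic cone~\cite{Pan}. The zigzags of Section~\ref{seams} are in the spirit of Nash--Kuiper corrugations.

The same method measures distortion in homotopy groups.

\begin{corollary}\label{distortion}
Let $u\in\pi_n(Y)$ have infinite order, and let $k$ be maximal such that $u$ is represented by a cycle in $F^k$. For $j\ge1$, the least Lipschitz constant in the class $ju$ lies between $cj^{1/(n+k-1)}$ and $Cj^{1/(n+k-1)}\ell(j)^C$.
\end{corollary}

Here $k=1$ exactly when $u$ has nonzero rational Hurewicz image. So these are the only undistorted classes, as Gromov conjectured~\cite{Gro}. The logarithm cannot always be dropped \cite[Theorem C]{BM}.

We do not determine the exact power of the logarithm when (E) fails, nor the best $p$ in Theorem~\ref{thick}.

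\section{Overview}

All domains have dimension at most $m$. Constants $C$ depend on $Y$, $m$ and any data explicitly fixed, but never on $K$, $R$, $M$ or $\tau$. Always $M\ge1$, and $x\pl y$ means $x\le Cy^C$. An \textbf{$R$-complex} is a finite cubical complex whose cubes have side $R\ge1$. Every finite complex $X$ is biLipschitz to a $1$-complex, and $X_R$ denotes the latter stretched by the factor $R$.

\begin{definition}
Let $1\le r\le R$. We say that $\tau$-fields can be \textbf{combed from $R$ to $r$ at cost $\Gamma=\Gamma(M)$} if the following holds. For every $R$-complex $K$, subcomplex $A$, and $\tau$-field $\omega$ with $\|\omega\|_R\le M$ and $\|\omega|_A\|_r\le M$, there is a gauge $\xi$ with
\[\xi|_A=0,\qquad\|\xi\|_R\le\Gamma,\qquad\|\omega^\xi\|_r\le\Gamma.\]
\end{definition}

Everything rests on the next statement.

\begin{lemma}\label{main}
Fields can be combed from $R$ to $1$ at a cost $\pl M\ell(R)$.
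\end{lemma}

The proof has three stages.
\begin{itemize}
\item For $0$-fields the statement follows from Theorem~\ref{known}. Applying it over a bounded range of scales at a time, we comb fields with a loss of $R^\eps$.
\item Combed fields on adjacent cubes that nearly match can be joined along a thin seam, and then the loss occurs only in the seam. We remove it by pulling back along a mapping that is almost $1$-Lipschitz and contracts strongly over the seam.
\item Repeating this on a sequence of scales converts a combed $0$-field into a combed field at bounded cost.
\end{itemize}
The lemma reduces our theorems to questions about potentials. These turn out to be finite-dimensional and semialgebraic.

\section{Fields}

We use the following estimates freely. Let $1\le r\le R$.
\begin{itemize}
\item We have $\|[\beta,\beta']\|_r\le C\|\beta\|_r\|\beta'\|_r$ and $\|\partial_j\beta\|_r\le Cr^{-j}\|\beta\|_r$. Consequently
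\begin{equation}\label{compare}
\|\ph(\eta)-\ph_\tau(\eta)\|_r\le CM^C/r\qquad\text{if }\|\eta\|_r\le M.
\end{equation}
\item If $\|\omega\|_r,\|\xi\|_r,\|\omega^\xi\|_r\le M$, then $\|d\omega\|_r,\|d\xi\|_r\pl M$. This follows from the field equation and from \eqref{gauge}, where the operator in front of $D_\tau\xi$ is unipotent.
\item For $p\in\{0,1\}$ and $\beta\in\A^p$ we have $\|\beta\|_R\le(r/R)^{1-p}\|\beta\|_r$ and $\|\beta\|_r\le(R/r)^m\|\beta\|_R$. Stretching the metric by $M$ divides $\|\beta\|_r$ by at least $M^{p+1}$ and at most $M^m$.
\item Let $\delta_\lambda$ be the Lie algebra endomorphism that multiplies $\g^k_q$ by $\lambda^{q+k}$. Then $\delta_\tau D=D_\tau\delta_\tau$ and $\delta_\lambda D_0=D_0\delta_\lambda$. The norm $\|\beta\|_R$ on $X_R$ equals $|\delta_{1/R}\beta|$ on $X$.
\end{itemize}
We also use the coisoperimetric inequality \cite[Lemma 2--2]{Man}, \cite[\S2]{BM}: on a fixed finite pair, an exact form $\beta$ has a primitive of norm at most $C|\beta|$. The primitive is built by coning off cell by cell, and can be taken linear in $\beta$.

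\begin{lemma}\label{basic}
Let $\omega,\omega'$ be $\tau$-fields on $K$ with $\|\omega\|_R,\|\omega'\|_R\le M$.
\begin{enumerate}
\item If $K$ is a cube of side at most $R$, then $\omega'=\omega^\xi$ with $\|\xi\|_R\le CM^C\|\omega-\omega'\|_R$. In particular, $\omega'$ has a potential of norm $\pl M$ on scale $R$.
\item If $K=K'\times[0,R]$, the two ends of $\omega$ differ by a gauge $\xi$ with $\|\xi\|_R\pl M$. It vanishes on any subcomplex over which $\omega$ is pulled back from $K'$.
\item Let $K$ be $S^m_R$, or an $m$-cube of side $R$ on whose boundary $\omega=\omega'$. Let $v$ be the volume form of $K$, normalized to have integral $1$. Then $\omega^\xi=\omega'+v\otimes z$, where $z\in\g_{m-1}$ is a cycle, $\xi|_{\partial K}=0$, and $\|\xi\|_R,\|v\otimes z\|_R\pl M$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two $\tau$-fields agree in lengths below $k$, the field equation shows that their difference in length $k$ is closed. A gauge $\xi$ of length $k$ adds $d\xi$ in length $k$ and changes nothing shorter. So we can make the fields agree one length at a time, in at most $m$ steps, by taking primitives. Each primitive costs a factor $CR$, which the norms absorb. This proves (1). For (2), compare $\omega$ with the pullback of its first end, and obtain primitives by integrating along $[0,R]$.

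For (3), suppose $\omega-\omega'=v\otimes z$ in lengths below $k$. Brackets with $v\otimes z$ vanish for reasons of degree, so $d(\omega-\omega')^k=v\otimes z'$ for some $z'$. Stokes' theorem gives $z'=0$. The cohomology of $(K,\partial K)$ in positive degrees is spanned by $v$, so the induction continues. At the end the field equation says that $z$ is a cycle.
\end{proof}

The identification $\pi_m(Y)\otimes\R=H_{m-1}(\g,\partial)$ sends $f$ to $[z]$ when $f^*\theta$ is gauge equivalent to $v\otimes z$. It is defined over $\mathbb Q$, and the Hurewicz map is induced by the projection $\g\to W$ \cite{FHT,Bergl}.

\begin{theorem}[Shadowing principle, {\cite[Theorem 4--1]{Man}}; see \cite{BM} for flat forms]\label{shadow}
Let $K$ be an $R$-complex and $A$ a subcomplex. Let $f:K\to Y$ be Lipschitz, and $1$-Lipschitz on $A$. Let $\omega=(f^*\theta)^\xi$, where $\xi|_A=0$ and $\|\omega\|_1\le1$. Then $f$ is homotopic rel $A$ to a $C$-Lipschitz mapping $g$. If $A$ is empty, we may also arrange $\omega=(g^*\theta)^\zeta$ with $\|\zeta\|_1\le C$.
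\end{theorem}

The original statement uses the Sullivan minimal model and DGA homotopies. To translate it, compose with a fixed homotopy equivalence between that model and $C^*(\g,\partial)$, which changes bounds only by constants. A gauge $\xi$ gives a homotopy $\omega^{t\xi}$, and a homotopy gives a gauge by Lemma~\ref{basic}(2).

\begin{corollary}\label{realize}
Let $f:X\to Y$ be null-homotopic and $R$-Lipschitz, and let $T\ge R$. Suppose a field $\omega$ on $X_R\times[0,T]$ has ends $f^*\theta$ and $0$, and $\|\omega\|_1\le M$. Then $f$ has a $(CMT)_t\times(CMR)_x$-Lip null-homotopy.
\end{corollary}

\begin{proof}
Fields on $X\times[0,1]$ with zero ends, modulo gauges vanishing at the ends, form a nilpotent Lie group. Its elements are represented by $dt\wedge\nu$, with $\nu$ in a fixed finite-dimensional space of $D$-closed gauges. This group is the real Malcev completion of $\pi_1(\operatorname{Map}(X,Y),\mathrm{const})$, so the image of the latter is cocompact \cite{Sul,Bergl}. After appending some $dt\wedge\nu$ with $|\nu|\le C$ on $X$, the field $\omega$ is therefore in the relative class of an actual null-homotopy. Stretch the metric by $CM$ and apply Theorem~\ref{shadow}.
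\end{proof}

\section{Combing with a loss}\label{loss}

To prove that combing is possible at a cost $\pl M\Lambda$, where $\Lambda\ge1$, it suffices to treat $(K,A)=(Q,\partial Q)$ for single cubes $Q$. Indeed, suppose the field is combed on $A\cup K^{(j-1)}$. Comb each remaining $j$-cube rel boundary. Extend the resulting gauge over the higher cubes, by pulling back radially and multiplying by a $C/R$-Lipschitz cutoff. This controls $\|\xi\|_R$ and $\|d\xi\|_R$, so the bounds stay polynomial through the $m$ steps.

\begin{proposition}\label{formal}
$0$-fields can be combed from $R$ to $r$ at a cost $\pl M\ell(R/r)$.
\end{proposition}

\begin{proof}
Shrinking the metric by the factor $r$ and applying $\delta_{1/r}$ reduces to $r=1$. We use induction on $m$; for $m\le1$ all fields vanish. Let $\omega$ be given on an $m$-cube $Q$, let $\theta_0$ be the model $0$-field on $Y_0$, and let $\Gamma$ denote various quantities $\pl M\ell(R)$.

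The $0$-field $\omega|_{\partial Q}$ is trivial by Lemma~\ref{basic}(1). By Theorem~\ref{shadow} it equals $(g^*\theta_0)^\zeta$, where $g:\partial Q\to Y_0$ is null-homotopic and $\Gamma$-Lipschitz, and $\|\zeta\|_1\le\Gamma$. By Theorem~\ref{known}, $g$ has a $\Gamma$-Lipschitz extension to $Q$. Pull back $\theta_0$ and interpolate $\zeta$ on a collar. This gives a $0$-field $\omega'$ on $Q$ that agrees with $\omega$ on $\partial Q$ and has $\|\omega'\|_1\le\Gamma$.

It remains to correct its relative class. Fix a rational basis $z_i$ of the $\partial_0$-cycles in $\g_{m-1}$, each of pure length. Pulling back along a mapping that collapses subcubes, we may assume that $\omega'$ vanishes on disjoint cubes $Q_i$ of side comparable to $R$. Let $v_i$ be the pullback of the normalized volume form under a degree one collapse $Q_i\to S^m_R$. Lemma~\ref{basic}(3) takes $\omega$ to $\omega'+v\otimes\sum c_iz_i$, with $\|v\otimes c_iz_i\|_R\le\Gamma$. Choose $\beta_i$ vanishing on $\partial Q$ with $d\beta_i=v_i-v$ and $|\beta_i|\le CR^{1-m}$. The gauge $\sum\beta_i\otimes c_iz_i$ takes our $0$-field to $\omega'+\sum v_i\otimes c_iz_i$. So it suffices to comb $v\otimes c_iz_i$ on $S^m_R$ and pull the gauge back to $Q_i$.

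Let $k$ be the length of $z_i$. If $k=1$, then $\|v\otimes c_iz_i\|_1\le\Gamma$ already. If $k\ge2$, then $m\ge3$ and $z_i$ has zero Hurewicz image. By the relative Hurewicz theorem, a nonzero multiple $jz_i$ is represented by a fixed Lipschitz mapping $\psi$ from $S^m$ to the $(m-1)$-skeleton $Z$ of $Y_0$. We take $j$ of the same sign as $c_i$. Write $\psi^*\theta_0=(v\otimes jz_i)^{\zeta_0}$, and define $\lambda\ge0$ by $\lambda^{m-1+k}j=c_i$. Then $\lambda\le\Gamma R$ and
\[\psi^*(\delta_\lambda\theta_0)=(v\otimes c_iz_i)^{\delta_\lambda\zeta_0}.\]
We have $\|\delta_\lambda\zeta_0\|_R\le\Gamma$ on $S^m_R$ and $\|\delta_\lambda\theta_0\|_R\le\Gamma$ on $Z_R$. By induction $\delta_\lambda\theta_0$ can be combed on $Z_R$. Pulling that gauge back by $\psi$ finishes the proof.
\end{proof}

\begin{proposition}\label{rough}
For $0<\eps\le1$, fields can be combed from $R$ to $1$ at cost $C_\eps M^{2m+1}R^\eps$.
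\end{proposition}

\begin{proof}
Let $\lambda\ge3$ be an integer and $R\ge\lambda^m$. We first comb from $R$ to $r=R/\lambda$ at a cost $\pl M\log\lambda$. On a cube write $\omega=\ph(\eta)$ with $\|\eta\|_R\pl M$. Since $(R/r)^m\le R$, estimate \eqref{compare} gives $\|\omega-\ph_0(\eta)\|_r\pl M$. So Proposition~\ref{formal} applies to $\ph_0(\eta)$ rel boundary and gives a gauge $\xi$. By \eqref{compare} again, $\omega^\xi=\ph(\eta*\xi)$ differs from the combed $0$-field $\ph_0(\eta*\xi)$ by $\pl M\log\lambda$ on scale $r$.

Now stretch the metric by $M$, which reduces the proposition to $M=1$. Let $\Lambda=C(\log\lambda)^C\ge2$ be the cost of the step above for $M=1$. Given $0<\eps'\le1$, fix $\lambda$ so that $\Lambda\le(\lambda/\Lambda)^{\eps'}$. Perform the step, subdivide into cubes of side $R/\lambda$, and stretch by $\Lambda$. We return to the initial situation, with $M=1$ and with $R$ replaced by $R\Lambda/\lambda$.

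Repeat until the side is less than $\lambda^m$; then $\|\omega\|_1\le\lambda^{m^2}$. The number $J$ of steps satisfies $(\lambda/\Lambda)^J\le R$, so the total stretch $\Lambda^J$ is at most $R^{\eps'}$. In the original metric the final field has norm at most $\lambda^{m^2}R^{m\eps'}$ on scale $1$. Each gauge has norm at most $\Lambda R^{m\eps'}$ on scale $R$, so their product has norm at most $C(J\Lambda R^{m\eps'})^m$. Since $J\le\log_2R$, a small enough $\eps'$ works.
\end{proof}

\section{Seams}\label{seams}

\subsection{A mapping that contracts over the grid}

\begin{lemma}\label{contract}
There is $a=a(m)\ge1$ such that for every small $\eps>0$ some $(1+\eps)$-Lipschitz mapping $\Psi:\R^m\to\R^m$ has the following properties. It moves points by at most $\eps$. It is locally $\eps$-Lipschitz on the preimage of the open $\eps^a$-neighborhood of $\bigcup_i\{x_i\in\Z\}$.
\end{lemma}

\begin{proof}
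We first treat one family of hyperplanes, $\{y\in\Z\}$ in coordinates $(x_1,\dots,x_{m-1},y)$, and allow $C\eps$ in place of $\eps$. Let $z(x)=\dist(x,\Z)$, and let $\chi(x,u)$ be the indicator function of $\{|u-z(x)|\le\eps\}$. Put
\[\bar\chi(u)=\int_0^1\chi(x,u)\,dx\le4\eps,\qquad\psi(x,u)=\int_0^x\bigl(\chi(x',u)-\bar\chi(u)\bigr)\,dx'.\]
The function $\psi$ is periodic in $x$, bounded by $4\eps$, and $8$-Lipschitz in $u$. Let $p_i=\eps^{3i}$ and
\[u_0=\sin2\pi y,\qquad u_i=u_{i-1}/\eps-z(x_i/p_i)\quad(1\le i<m).\]
Then $u_i$ is $7/p_i$-Lipschitz. If $|u_{i-1}|>\eps$, then $|u_i|>\eps$ and the two have the same sign.

For $j\in\Z$ let $I_j$ be the component of $\{y:|\sin2\pi y|\le\eps\}$ containing $j$. Let $G(y)$ equal $j$ on $I_j$ and be linear in between. Define
\begin{align*}
\Psi_i&=x_i-p_i\,\psi(x_i/p_i,\,u_{i-1}/\eps)\qquad(i<m),\\
\Psi_m&=G(y)+p_m\max\bigl(-\eps,\min(\eps,u_{m-1})\bigr).
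\end{align*}
Points move by at most $C\eps$. The function $u_{i-1}$ does not depend on $x_i$. So, up to an error $C\eps$, the matrix $d\Psi$ is almost everywhere diagonal with entries $0$ and $1$. The $i$-th entry is $0$ where $|u_i|\le\eps$, and the last one is $0$ where $y\in\bigcup I_j$. In particular $\Psi$ is $(1+C\eps)$-Lipschitz.

Suppose $|\Psi_m-j|<p_m\eps=\eps^{3m+1}$. Then $|y-j|<1/4$. If $y\notin I_j$, both $G(y)-j$ and $u_{m-1}$ have the sign of $y-j$, and $|u_{m-1}|>\eps$, a contradiction. Hence $y\in I_j$ and $|u_{m-1}|<\eps$, and so $|u_i|\le\eps$ for all $i$. Thus $|d\Psi|\le C\eps$ almost everywhere on this open set.

For the whole grid take $\Psi^{(1)}\circ\dots\circ\Psi^{(m)}$, where $\Psi^{(i)}$ treats the $i$-th family with parameter $\eps_i$. Choose $\eps_m=\eps^2$ and $\eps_{i-1}=\eps_i^{3m+2}$. The mappings applied after $\Psi^{(i)}$ move points by less than $\frac12\eps_i^{3m+1}$ in total. So the lemma holds with $\eps^a=\eps_1^{3m+2}$.
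\end{proof}

\subsection{Patching}

For a finite union $K$ of cubes of a grid in $\R^m$, let $K^-$ be the union of those cubes that lie in the interior of $K$.

\begin{lemma}\label{patch}
For each $\gamma\in(0,1)$ there is $\kappa>0$ such that the following holds for large $s$, with $\rho=s^{1-\gamma}$ and $1\le B\le s^\kappa$. Let $K\subset\R^m$ be a finite union of cubes of the grid of side $s$, and let $\omega$ be a field on $K$ with $\|\omega\|_\rho\le s^\kappa$. Suppose each cube $P$ of $K$ carries a gauge $\xi_P$ with
\[\|\xi_P\|_\rho\le s^\kappa,\qquad\|(\omega|_P)^{\xi_P}\|_1\le B.\]
Then there is a gauge $\xi$ on $K^-$ with
\[\|\xi\|_s\le1,\qquad\|\omega^\xi\|_1\le(1+s^{-\kappa})B.\]
It vanishes on the cubes at distance at least $2s$ from all $P$ with $\xi_P\ne0$.
\end{lemma}

\begin{proof}
In exponents below, $C$ does not depend on $\kappa$; multiplicative constants are absorbed by taking $s$ large. Increase $\rho$ by a factor of at most $2$ so that it divides $s$. Call $P$ active if $\xi_P\ne0$. The seam $\Sigma$ is the union of the cubes of side $\rho$ that lie in an active $P$ and touch $\partial P$.

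The gauges $\min(1,\dist(\cdot,\partial P)/\rho)\,\xi_P$ glue to a gauge $\xi_1$ on $K$. The field $\omega_1=\omega^{\xi_1}$ has $\|\omega_1\|_\rho\le s^{C\kappa}$, and $\|\omega_1\|_1\le B$ on the $\rho$-cubes outside the seam. Apply Proposition~\ref{rough} on the $\rho$-grid, rel those cubes, with exponent $\kappa$. We get $\omega_2=\omega_1^{\xi_2}$ with
\[\|\xi_2\|_\rho,\ \|\omega_2\|_1\le s^{C\kappa},\qquad\|\omega_2\|_1\le B\ \text{ on }K\setminus\Sigma.\]

Let $\eps=s^{-\gamma/2a}$, so that $\eps^as>2\rho$, and rescale the mapping $\Psi$ of Lemma~\ref{contract} to the $s$-grid. Let $\chi:\R^m\to[0,1]$ be $1/s$-Lipschitz, equal to $1$ within distance $s$ of the active cubes and to $0$ from distance $2s$ on. Then $\Phi=\id+\chi\cdot(\Psi-\id)$ is $(1+2\eps)$-Lipschitz and moves points by at most $\eps s$, so $\Phi(K^-)\subset K$.

We estimate $\Phi^*\omega_2$ on two open sets that cover $K^-$. On the preimage of the open $\rho$-neighborhood of $\Sigma$, the mapping $\Phi=\Psi$ is locally $\eps$-Lipschitz, and $\|\Phi^*\omega_2\|_1\le\eps s^{C\kappa}$. On the preimage of the complement of $\Sigma$ we have $\|\Phi^*\omega_2\|_1\le(1+2\eps)^mB$.

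The straight homotopy from $\id$ to $\Phi$ is $C$-Lipschitz on $K^-\times[0,\eps s]$. By Lemma~\ref{basic}(2), $\Phi^*\omega_2=\omega_2^{\xi_3}$ with $\|\xi_3\|_{\eps s}\le s^{C\kappa}$. So $\xi=\xi_1*\xi_2*\xi_3$ has $\|\xi\|_s\le\eps\|\xi\|_{\eps s}\le\eps s^{C\kappa}$, and it vanishes where required. It remains to choose $\kappa$ with $C\kappa<\gamma/2a$.
\end{proof}

\subsection{Changing the differential}

\begin{proposition}\label{transfer}
Fix $0<c\le1/2$ and put $\gamma=c/2m$. On an $m$-cube $Q$ of side $R\ge1$, let $\omega$ be a field and $h$ a $\tau$-field with
\[\|h\|_1\le1,\qquad\|\omega-h\|_R\le R^{-c}.\]
Then there is a gauge $\xi$ with $\|\xi\|_{R^{1-\gamma}}\le1$ and $\|\omega^\xi\|_1\le C$.
\end{proposition}

\begin{proof}
Let $B(R)$ be the infimum of the constants $C\ge1$ that work for this $R$ and all $\tau,h,\omega$. The choice $\xi=0$ shows $B(R)\le1+R^m$. Let $R$ be large, and put $s=R/\lceil R^\gamma\rceil$ and $\rho=s^{1-\gamma}$. Then $R^c\le s\le R^{1-\gamma}$ and $(R/\rho)^m\le R^c$, so $\|\omega\|_\rho\le2$.

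Proposition~\ref{rough}, on a grid of side between $\rho$ and $2\rho$, gives $\xi$ with $\|\omega^\xi\|_1\le C_\eps R^\eps$ and $\|\xi\|_s\le C_\eps R^\eps\rho/s$. Hence $B(R)=O(R^\eps)$ for every $\eps>0$. In particular $B(s)<s^\kappa$ for large $R$, where $\kappa$ is given by Lemma~\ref{patch}.

Pull $\omega$ and $h$ back by the nearest point projection to the cube $K$ of side $R+2s$ with $K^-=Q$. Fix $B$ with $B(s)<B\le s^\kappa$. On each $s$-cube $P$ write $h=\ph_\tau(\eta)$ with $\|\eta\|_s\le C$, and consider the field $\omega_P=\ph(\eta)$. By \eqref{compare},
\[\|\omega_P-h\|_s\le C/s\le s^{-c},\qquad\text{and so}\qquad\|\omega_P-\omega\|_R\le CR^{-c}.\]
By the second inequality and Lemma~\ref{basic}(1), $\omega_P=\omega^\zeta$ with $\|\zeta\|_R\le CR^{-c}$, and therefore $\|\zeta\|_\rho\le C$. By the first inequality and the definition of $B(s)$, there is $\zeta'$ with $\|\zeta'\|_\rho\le1$ and $\|\omega_P^{\zeta'}\|_1\le B$. Lemma~\ref{patch}, applied to $\xi_P=\zeta*\zeta'$, now gives
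\[B(R)\le(1+s^{-\kappa})B(s)\]
for all large $R$. Since $s\le R/2$ and $\prod_j(1+2^{-j\kappa})<\infty$, the function $B$ is bounded.
\end{proof}

\section{Proof of the main lemma}

As explained in Section~\ref{loss}, it suffices to comb a field $\omega$ on an $m$-cube $Q$ rel boundary. For convenience let $Q$ have side $3R$, and let $Q'$ be the concentric cube of side $R$. We may assume $R$ large. Again $\Gamma$ denotes quantities $\pl M\ell(R)$. Put $\gamma=1/4m$, and choose $\rho\in[R^{1-\gamma},2R^{1-\gamma}]$ dividing $R$.

Pull $\omega$ back by the mapping that expands $Q'$ onto $Q$ and projects the rest radially to $\partial Q$. By Lemma~\ref{basic}(2) this amounts to a gauge that vanishes on $\partial Q$ and has norm at most $\Gamma$ on scale $R$. So we may assume $\|\omega\|_1\le\Gamma$ outside the interior of $Q'$.

\subsection{The inner cube}

On $Q'$ write $\omega=\ph(\eta)$ with $\|\eta\|_R\le\Gamma$. By \eqref{compare}, $\|\ph_0(\eta)\|_\rho\le\Gamma$ on $\partial Q'$. Use Proposition~\ref{formal} twice. First comb $\ph_0(\eta)$ on $\partial Q'$ from $\rho$ to $1$, with $A$ empty, and extend the gauge inward. Then comb on $Q'$ from $R$ to $1$ rel boundary. The product $\xi_1$ of the two gauges satisfies
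\[\|\xi_1\|_R\le\Gamma,\qquad\|\xi_1|_{\partial Q'}\|_\rho\le\Gamma,\qquad\|h\|_1\le\Gamma\quad\text{for }h=\ph_0(\eta*\xi_1).\]
By \eqref{compare}, $\|\omega^{\xi_1}-h\|_R\le\Gamma/R$. After the metric is stretched by $\Gamma$, Proposition~\ref{transfer} applies with $c=1/2$. Undoing the stretch, we get $\xi_2$ with $\|\xi_2\|_\rho\le\Gamma$ such that $\xi_3=\xi_1*\xi_2$ satisfies $\|\omega^{\xi_3}\|_1\le\Gamma$ on $Q'$.

\subsection{Restoring the boundary values}

On $\partial Q'$ the norms of $\xi_3$, $\omega$ and $\omega^{\xi_3}$ on scale $\rho$ are at most $\Gamma$, hence so is that of $d\xi_3$. Extend $\xi_3$ outward by the nearest point projection to $\partial Q'$, cutting it off linearly within distance $\rho$. The field $\omega'=\omega^{\xi_3}$ then has $\|\omega'\|_\rho\le\Gamma$ on all of $Q$.

We apply Lemma~\ref{patch} to $\omega'$ with $s=R/10$, with $B=\Gamma$, and with $\gamma/2$ in place of $\gamma$. Take $\xi_P=0$ for $P\subset Q'$ and $\xi_P=-\xi_3|_P$ otherwise. The hypotheses hold if $\Gamma\le s^\kappa$. We may assume this: otherwise $R\pl M\ell(R)$, and the zero gauge already combs $\omega$ at an acceptable cost.

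All active cubes touch $Q'$. So the resulting gauge $\xi_4$ vanishes near $\partial Q^-$ and extends by zero to $Q$. The product $\xi_3*\xi_4$ vanishes on $\partial Q$, has norm at most $\Gamma$ on scale $R$, and takes $\omega$ to a field of norm at most $2\Gamma$ on scale $1$. This proves Lemma~\ref{main}.\qed

\section{Proof of the main theorems}

Fix $X$. The \textbf{size} $\sz\beta$ of $\beta\in\A^p(X)$ is the least $R\ge1$ with $|\delta_{1/R}\beta|\le1$, that is, with $\|\beta\|_R\le1$ on $X_R$. A bound $\|\beta\|_R\le M$ on $X_R$ implies $\sz\beta\le MR$. Let $\mathcal N(R)$ be the infimum of those $R'\ge R$ for which every trivial field of size at most $R$ has a potential of size at most $R'$.

\subsection{Potentials}

Condition (P) is equivalent to
\begin{equation}\label{strict}
\im\partial\cap F^{k+1}=\partial F^k\qquad\text{for all }k\ge1.
\end{equation}
Indeed, the associated graded space of $\im\partial$ contains $\im\partial_0$. By descending induction on $k$ in each degree, the two coincide exactly when \eqref{strict} holds. They also coincide exactly when $\partial$ and $\partial_0$ have equal ranks in every degree, which is (P).

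\begin{lemma}\label{pot}
Always $\mathcal N(R)\pl R$. If {\rm(P)} holds, then $\mathcal N(R)\le CR$.
\end{lemma}

\begin{proof}
Choose a linear $\sigma:\g\to\g$ of degree $1$ with $\partial\sigma\partial=\partial$. Under \eqref{strict} choose it with $\sigma F^{k+1}\subset F^k$. Its norm on scale $R$ is then at most $C$, and in general it is $\pl R$. Put $\pi=1-\partial\sigma-\sigma\partial$. Then $\partial\pi=\pi\partial=0$, and $1-\pi=D\sigma+\sigma D$ on $\A^*(X)$.

Suppose $\omega=\ph(\eta)$ involves only forms of degree at least $p$, and let $\omega_p$ be its part of form degree $p$. Write $\equiv$ for equality modulo forms of degree above $p$. Gauges involve only forms of positive degree, so \eqref{gauge} gives $\omega\equiv D\eta$. Hence
\[\omega\equiv D\sigma\omega+\pi\omega,\qquad\pi\omega\equiv d\pi\eta.\]
Thus $\pi\omega_p=d\beta$ with $\|\beta\|_R\le C\|\pi\omega\|_R$ on $X_R$. The field equation gives $\partial\omega_p=0$, so $D\pi\beta=\pi^2\omega_p=\pi\omega_p$. For $\xi=\sigma\omega+\pi\beta$ we obtain $D\xi\equiv\omega$, and so $\omega^{-\xi}\equiv0$. After at most $\dim X$ such steps the field is zero. All norms on scale $R$ are bounded polynomially in those of $\omega$ and $\sigma$.
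\end{proof}

The next lemma is the usual Kuranishi gauge fixing, with bounds.

\begin{lemma}\label{finite}
There are a finite-dimensional space $V$ and a polynomial map $y\mapsto\eta(y)$ from $V$ to a finite-dimensional space of gauges, with $\eta(0)=0$, such that $\mu(y)=\ph(\eta(y))$ has the following properties.
\begin{enumerate}
\item Every trivial field of size at most $R$ equals $\mu(y)^\xi$ with $\sz\mu(y),\sz\xi\le CR$.
\item If $\mu(y)$ and one of its potentials have size at most $R$, then $\mu(y)=\mu(y')$ with $\sz\eta(y')\le CR$ and $|y'|\pl R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the space of exact forms on $X$, let $S$ be a bounded linear choice of primitives on $\mathcal B$, and let $\mathcal H$ be a space of closed forms representing $H^*(X;\R)$. Then $\Omega^*(X)=\mathcal B\oplus\mathcal H\oplus S\mathcal B$, and the components of $\beta$ are bounded by $C(|\beta|+|d\beta|)$. Call $\beta$ reduced if its component $\beta_{\mathcal B}$ vanishes.

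A field is made reduced by applying the gauges $-S(\omega^k_{\mathcal B})$ for $k=1,2,\dots$ in turn. A potential is made reduced by replacing $\eta$ with $(-DS(\eta^k_{\mathcal B}))*\eta$ for $k=1,2,\dots$ in turn. This does not change its field, because $D$-closed gauges fix $0$. Both procedures keep all sizes below $CR$.

Finally, $\ph(\eta)^k=d\eta^k+q_k$, where $q_k$ is a polynomial in the shorter parts of $\eta$ and $d\eta$. So $\eta$ and $\ph(\eta)$ are both reduced exactly when $\eta^k=y^k-S((q_k)_{\mathcal B})$ for all $k$, for some $y\in V=\bigoplus_q\mathcal H^q\otimes\g_q$. This recursion defines $\eta(y)$.
\end{proof}

On the finite-dimensional spaces involved we may replace $|\cdot|$ by a Euclidean norm in which the bidegrees are orthogonal. This changes sizes by bounded factors and makes them semialgebraic. We use standard facts about semialgebraic sets from~\cite{BCR}. The function
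\[R\longmapsto\max\Bigl(R,\ \sup_{\sz\mu(y)\le R}\ \inf_{\mu(y')=\mu(y)}\sz\eta(y')\Bigr)\]
is finite by Lemmas~\ref{pot} and~\ref{finite}, and semialgebraic by the Tarski--Seidenberg theorem. It is therefore asymptotic to a multiple of $R^\alpha$ with $\alpha$ rational. By Lemma~\ref{finite},
\begin{equation}\label{power}
C^{-1}R^\alpha\le\mathcal N(R)\le CR^\alpha.
\end{equation}

\subsection{Proof of Theorem~\ref{exponent}}

\emph{Upper bound.} Let $f$ be null-homotopic and $L$-Lipschitz. The field $f^*\theta$ is trivial and has size at most $CL$. So it has a potential $\eta$ of size at most $R=CL^\alpha$. On $(X\times[0,1])_R$ the field $\ph((1-t)\eta)$ has norm at most $C$ on scale $R$, and its ends have norm at most $C$ on scale $1$. Comb it rel ends by Lemma~\ref{main} and apply Corollary~\ref{realize}. The resulting null-homotopy is $CR\,\ell(R)^C$-Lipschitz.

\emph{Lower bound.} Let $\omega$ be trivial of size at most $R$, and put $L=CR\,\ell(R)^C$. By Lemma~\ref{main} and Theorem~\ref{shadow}, $\omega$ differs by a gauge of size at most $CL$ from $f^*\theta$, where $f$ is null-homotopic and $L$-Lipschitz. By Lemma~\ref{basic}(2), an $L'$-Lipschitz null-homotopy of $f$ gives a potential of $f^*\theta$ of size at most $CL'$. So $\mathcal N(R)\le CN_{X,Y}(L)$, and \eqref{power} gives the bound.

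\emph{Spheres.} Let $X=S^n$. By Lemma~\ref{basic}(3) it suffices to consider the fields $v\otimes z$. If $v\otimes z=\ph(\eta)$, then $D\eta=v\otimes z$ by \eqref{gauge}, since $v$ has top degree. Integration gives
\begin{equation}\label{stokes}
z=\pm\partial\int_{S^n}\eta.
\end{equation}
Conversely, $v\otimes\partial w=\ph(\pm v\otimes w)$. Let $\alpha_n$ be the right side of \eqref{alpha}. Choose a basis $z_i$ of $\partial\g_n$ adapted to the filtration $F^k$, and write $z_i=\partial w_i$ with $w_i\in F^{b(z_i)}$. If $v\otimes\sum c_iz_i$ has size at most $R$, then $|c_i|\le CR^{n-1+a(z_i)}$. So $v\otimes\sum c_iw_i$ has size at most $CR^{\alpha_n}$, and $\alpha\le\alpha_n$.

For the reverse inequality fix $0\ne z\in\partial\g_n$, and a functional that vanishes on $\partial F^{b(z)+1}$ but not on $z$. The field $R^{n-1+a(z)}v\otimes z$ has size at most $CR$. If it has a potential of size $R'$, applying the functional to \eqref{stokes} gives $R^{n-1+a(z)}\le C(R')^{n+b(z)}$. Hence $\alpha=\alpha_n$.

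If (P) holds, then $\alpha(X,Y)=1$ by Lemma~\ref{pot}. If it fails, then by \eqref{strict} some boundary has $a(z)>b(z)+1$, and so some $\alpha_n>1$. The last assertion of the theorem is proved in the Appendix.\qed

\subsection{Proof of Theorem~\ref{linear}}

Theorem~\ref{exponent} gives (1)$\Rightarrow$(3) and (3)$\Rightarrow$(2). Assume (2), and let $f_0,f_1:S^n\to Y$ be homotopic and $L$-Lipschitz. After $O(L)$-Lipschitz homotopies both are based. The homotopies that express the group laws of $\pi_n$ come from fixed Lipschitz mappings of the domain, so they join $f_0$ to $(f_0-f_1)+f_1$ with constant $O(L)$. By (2), $f_0-f_1$ has an $O(L)$-Lipschitz extension to the ball. Contracting the ball to the base point removes this summand.\qed

\subsection{Proof of Theorem~\ref{thick}}

For formal $Y$ one can contract $\omega$ along the path $\delta_\tau\omega$, as in~\cite{Man}. In general $\delta_\tau\omega$ is only a $\tau$-field. We find a path of fields close to it and then correct that path.

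\begin{lemma}\label{path}
Fix an integer $p\ge1$. There is $c\in(0,1]$ such that the following holds for large $R$. If $\sz\mu(y_1)\le R$ and $|y_1|\le R^p$, then $(1,y_1)$ is joined to $(0,0)$ by a path of length at most $CR^p$ in the set
\[E_\eps=\bigl\{(\tau,y)\in[0,1]\times V:\ |y|\le R^p,\ |\delta_{1/R}(\mu(y)-\delta_\tau\mu(y_1))|\le\eps\bigr\},\qquad\eps=R^{-c}.\]
\end{lemma}

\begin{proof}
Let $\eps(R,y_1)$ be the infimum of those $\eps$ for which the two points lie in one component of $E_\eps$. Let $\eps(R)<\infty$ be its supremum over admissible $y_1$. Both functions are semialgebraic by Hardt's triviality theorem. We claim that $\eps(R)\to0$.

Otherwise there is a semialgebraic curve $y(R)$ of admissible points, continuous for $R\ge R_1$, with $\eps(R,y(R))$ bounded away from zero. The curve $\bar\mu(R)=\delta_{1/R}\mu(y(R))$ is bounded and semialgebraic, so it converges. Follow the path $(\tau,y(\tau R))$ from $\tau=1$ to $\tau=R_1/R$. Along it the error in the definition of $E_\eps$ is
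\[|\delta_\tau(\bar\mu(\tau R)-\bar\mu(R))|\le\tau\,|\bar\mu(\tau R)-\bar\mu(R)|,\]
which tends to $0$ uniformly in $\tau$. Continue along the segment to $(0,0)$, where the error is $O(1/R)$. This contradiction proves the claim.

A semialgebraic function that tends to zero is eventually less than some $R^{-c}$. By Hardt's theorem the connecting paths can be taken from one semialgebraic family. Each coordinate is then monotone on a bounded number of pieces, which bounds the length.
\end{proof}

Embed $X$ piecewise linearly in $\R^{m-1}$, for some $m$. After rescaling, there is a finite union $U$ of unit cubes that Lipschitz retracts onto $X$ and has $X\subset U^-$. Extend $f$ to $U$ by the retraction, put $\omega=f^*\theta$, and use the preceding lemmas for $U$. By Lemmas~\ref{pot} and~\ref{finite}, for $R=CL$ with $C$ large we have
\[\omega=\mu(y_1)^\xi,\qquad\sz\mu(y_1),\ \sz\xi\le R,\qquad|y_1|\le R^p,\qquad\|\omega\|_1\le1\ \text{ on }U_R.\]

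Traverse the path $(\tau(t),y(t))$ of Lemma~\ref{path} at constant speed over $[0,T]$, and keep it constant outside this interval. On $U_R\times\R$ consider the field
\[\tilde\omega=\ph\bigl(\eta(y(t))*\delta_{\tau(t)}\xi\bigr).\]
It equals $\omega$ for $t\le0$ and $0$ for $t\ge T$. All the data are polynomially bounded in $R$. So we can choose $T\pl R$, a multiple of $R$, such that the terms containing $dt$ have norm at most $1/R$ and $|\tau'|\le R^{-2}$.

The remaining terms are $\mu(y)^{\delta_\tau\xi}$. The $\tau$-field $\delta_\tau\omega$ is given by the same formula \eqref{gauge}, with $\delta_\tau\mu(y_1)$ in place of $\mu(y)$ and $D_\tau$ in place of $D$. Therefore each $R$-cube $P$ of $U_R\times[0,T]$ has a constant $\tau$ with
\[\|\tilde\omega-\delta_\tau\omega\|_R\le CR^{-c}\le R^{-c/2},\qquad\|\delta_\tau\omega\|_1\le1\qquad\text{on }P.\]
Put $\gamma=c/4m$ and $\rho=R^{1-\gamma}$, so that $\|\tilde\omega\|_\rho\le2$. Proposition~\ref{transfer} gives $\xi_P$ with $\|\xi_P\|_\rho\le1$ and $\|\tilde\omega^{\xi_P}\|_1\le C$. On the other cubes of $U_R\times[-5R,T+5R]$ put $\xi_P=0$.

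Lemma~\ref{patch} with $s=R$ now yields a field on $X_R\times[-4R,T+4R]$ with ends $f^*\theta$ and $0$, and with norm at most $C$ on scale $1$. Corollary~\ref{realize} finishes the proof.\qed

\subsection{Proof of Corollary~\ref{distortion}}

Let the cycle $z\in F^k$ represent $u$. The field $v\otimes jz$ has size at most $Cj^{1/(n+k-1)}$, so Lemma~\ref{main} and Theorem~\ref{shadow} give the upper bound. Conversely, let $ju$ have an $L$-Lipschitz representative. Lemma~\ref{basic}(3) gives a cycle $z'$ homologous to $jz$ with $\sz(v\otimes z')\le CL$. Apply a functional that vanishes on $F^{k+1}+\im\partial$ but not on $z$. This gives $j\le CL^{n+k-1}$.\qed

\section*{Appendix}

We prove the logarithmic lower bound in Theorem~\ref{exponent}. The claim below adapts the frequency argument of \cite[\S2]{BGM}.

Suppose (E) fails. Then there is a least $n$ for which some nonzero $x\in H^n(Y;\R)$ is killed by all graded ring homomorphisms $H^*(Y;\R)\to\Lambda^*\R^n$. Regard $x$ as a functional on $W_{n-1}$. Since $\partial_0$ is dual to the cup product, these homomorphisms correspond to the constant forms $h\in\bigoplus_q\Lambda^{q+1}\R^n\otimes W_q$ with
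\[\mathcal Q(h):=\partial_0h+\tfrac12[h,h]=0.\]
In particular $x$ vanishes on $W_{n-1}\cap\ker\partial_0$, so $n\ge4$. By the \L ojasiewicz inequality, $|x(h)|\le C|\mathcal Q(h)|^c$ for $|h|\le1$, with some $c\in(0,1]$.

\begin{claim}
If $\omega$ is a field on an $n$-cube $Q$ of large side $R$ and $\|\omega\|_1\le1$, then $\bigl|\int_Qx(\omega^1)\bigr|\le CR^n(\log R)^{-c/3}$.
\end{claim}

\begin{proof}
Extend $\omega$ by reflections to the torus $\R^n/2R\Z^n$. Put $h=\omega^1$, so that $dh=0$ and $\mathcal Q(h)=-d\omega^2$. A subscript $r$ denotes convolution with the Gaussian of width $r$. Let $\lambda=\log R$, and consider the widths $\lambda^{2j}\le\sqrt R$, $j\ge0$. The Gaussian multipliers decrease with the width. By Plancherel's theorem, the mean squares of the differences between consecutive smoothings of $h$ thus have sum at most $C$. So for one of these widths $r$, the form $h'=h_{\lambda^2r}$ differs from $h_r$ by at most $C\lambda^{-1/3}$ in the mean.

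Since $h$ is closed, $h-h_r=d\beta$ with $|\beta|\le Cr$. Hence
\[\mathcal Q(h_r)=-d\omega^2-\partial_0d\beta-\tfrac12d[\beta,h+h_r]\]
has a primitive of norm at most $Cr$, and $|\mathcal Q(h_r)_{\lambda r}|\le C/\lambda$. Also $|\mathcal Q(h')-\mathcal Q(h')_{\lambda r}|\le C/\lambda$, because $h'$ is $C/(\lambda^2r)$-Lipschitz. So the mean of the pointwise norm of $\mathcal Q(h')$ is at most $C\lambda^{-1/3}$. By Jensen's inequality, that of $x(h')$ is at most $C\lambda^{-c/3}$. Finally $h-h'$ has a primitive of norm at most $C\sqrt R$, so its integral over $Q$ is $O(R^{n-1/2})$.
\end{proof}

The subalgebra $\g'$ generated by $W_{\le n-2}$ is the model of a finite complex with cohomology ring $H^*(Y)/H^{\ge n}(Y)$. By minimality of $n$, this ring satisfies (E). Choose $e\in W_{n-1}$ with $x(e)=1$. On $S^{n-1}=\partial[0,1]^n$ consider the field $\omega_*=R^nv\otimes\partial e$. It has size at most $CR$, takes values in $\g'$, and is trivial over $\g$.

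Lemma~\ref{main} for $\g'$ gives a $\g'$-valued gauge $\xi$ with $\|\omega_*^\xi\|_1\le C$ on $S^{n-1}_R$. Theorem~\ref{shadow} for $Y$ then gives a null-homotopic $CR$-Lipschitz mapping $f$ that shadows $\omega_*^\xi$. A null-homotopy of $f$ extends $\omega_*^\xi$ to a field $\omega=\ph(\eta)$ on the cube. It has $\|\omega\|_1\le1$ once the cube is stretched to side $R'=CN_{S^{n-1},Y}(CR)$.

On the boundary, $\eta*(-\xi)$ is a potential of $\omega_*$, and $\xi$ has no component in $W_{n-1}$. The part of length two in \eqref{stokes} therefore reads
\[R^n\partial_0e=\pm\partial_0\int_{S^{n-1}}\eta^1=\pm\partial_0\int_{[0,1]^n}\omega^1.\]
Since $x$ vanishes on $\ker\partial_0$, we get $|\int x(\omega^1)|=R^n$. The claim gives $R^n\le C(R')^n(\log R')^{-c/3}$. Hence $N_{S^{n-1},Y}(L)\ge C^{-1}L(\log L)^{c/3n}$.\qed

\begin{thebibliography}{99}
\bibitem{Berd} A.~Berdnikov, \emph{Lipschitz homotopies of mappings from 3-sphere to 2-sphere}, arXiv:1811.02606.
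\bibitem{BGM} A.~Berdnikov, L.~Guth, F.~Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi 12 (2024), e2.
\bibitem{BM} A.~Berdnikov, F.~Manin, \emph{Scalable spaces}, Invent. Math. 229 (2022).
\bibitem{Bergl} A.~Berglund, \emph{Rational homotopy theory of mapping spaces via Lie theory for $L_\infty$-algebras}, Homology Homotopy Appl. 17 (2015).
\bibitem{BMW} J.~Block, F.~Manin, S.~Weinberger, \emph{Persistent homology of function spaces}, arXiv:2505.16907.
\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{CDMW} G.~Chambers, D.~Dotterrer, F.~Manin, S.~Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. 31 (2018).
\bibitem{CMW} G.~Chambers, F.~Manin, S.~Weinberger, \emph{Quantitative nullhomotopy and rational homotopy type}, Geom. Funct. Anal. 28 (2018).
\bibitem{Chen} K.-T.~Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977).
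\bibitem{FHT} Y.~F\'elix, S.~Halperin, J.-C.~Thomas, \emph{Rational homotopy theory}, Springer, 2001.
\bibitem{Gro} M.~Gromov, \emph{Quantitative homotopy theory}, in Prospects in Mathematics, Amer. Math. Soc., 1999.
\bibitem{HS} S.~Halperin, J.~Stasheff, \emph{Obstructions to homotopy equivalences}, Adv. Math. 32 (1979).
\bibitem{Man} F.~Manin, \emph{Plato's cave and differential forms}, Geom. Topol. 23 (2019), 3141--3202.
\bibitem{Pan} P.~Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).
\bibitem{Sul} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).
\bibitem{Whi} H.~Whitney, \emph{Geometric integration theory}, Princeton Univ. Press, 1957.
\end{thebibliography}

\end{document}
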